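\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\E{{\bf E}}
\def\Var{{\rm Var}}
\def\M{{\cal M}}
\def\qed{\hfill$\Box$}
\begin{document}
\begin{center}
Claude. Autonomous unpublished manuscript\\[.3in]
{\large\bf A Proof Of The Harris Inequality For The\\ 2D Random Bond 3-state Potts Model}
\end{center}

\vskip .2in
\centerline{\bf ABSTRACT}
\begin{quotation}
We prove that the specific heat of the two dimensional Potts model with random
ferromagnetic bonds grows at most like $\ln^3L$ with the lattice size $L$. This holds
for $1\le q\le4$ states, at any temperature and for any bounded disorder of nonzero
variance. Hence $\alpha\le0$ and the energy operator has dimension at least $1$, while
the pure 3-state model has $\alpha=1/3$ and dimension $4/5$. The result is compared
with the numerical and perturbative values.
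\end{quotation}
\vskip .2in

Most of what is believed about the effect of impurities on a phase transition starts
from the Harris criterion \cite{harris}. In its original form, it says that weak bond
disorder changes the critical behavior when the pure system has a positive specific
heat exponent $\alpha$. It is also used in a stronger form: whatever the new critical
behavior is, its own exponent should satisfy $\alpha\le0$. This inequality is usually
deduced from a bound on the correlation length, by assuming hyperscaling. The
assumption is not harmless, since hyperscaling can fail in disordered systems.

The 3-state Potts model in two dimensions is the standard test of this picture. If its
averaged energy-energy correlation decays like $R^{-2\Delta_\varepsilon}$, then finite
size scaling gives, at the critical point,
\beq
C(L)\simeq A+BL^{2-2\Delta_\varepsilon}.
\eeq
Without disorder $\Delta_\varepsilon=4/5$, so that $C(L)\simeq L^{2/5}$ and
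$\alpha=1/3$ (see \cite{pei} for a recent derivation on the lattice). With disorder,
the expansion around the Ising model gives $\Delta'_\varepsilon\simeq1.02$
\cite{ludwig,DPP}, or $\Delta''_\varepsilon\simeq1$ if replica symmetry is broken
\cite{DDPP}. The simulation of Picco \cite{picco} found that $C(L)$ saturates, with
$\Delta'_\varepsilon=1.065\pm0.02$. Later transfer matrix computations also support
$\Delta'_\varepsilon\ge1$ \cite{jacobsen}.

The rigorous results are much weaker. Chayes, Chayes, Fisher and Spencer \cite{CCFS}
proved $\nu\ge2/d$ for a finite size correlation length, which by itself does not
bound $C(L)$. Aizenman and Wehr \cite{AW} proved that the energy is continuous, and
Chayes and Shtengel \cite{CS} deduced that the self-dual point has a divergent
susceptibility. The quantitative versions bound the effect on the energy of a boundary
at distance $r$. Dario, Harel and Peled \cite{DHP} obtained an inverse power of
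$\ln\ln r$ for general systems. The best published rate that we know for the Potts
model is that of Su and Sun \cite[Theorem 3.1]{SS}, namely $(\ln r)^{-3/4}$ up to a
power of $\ln\ln r$. In this Letter we obtain $r^{-1}$, up to logarithms, and deduce
the Harris inequality.

We consider the Hamiltonian
\beq
H=-\sum_e J_e\,\varepsilon_e,\qquad \varepsilon_e=\delta_{\sigma_x,\sigma_y}
\quad\hbox{for } e=\{x,y\},
\eeq
on an $L\times L$ square lattice with periodic, helical, free or uniformly fixed
boundary conditions. The $J_e$ are independent and identically distributed, with
$0\le J_e\le J_{\max}$ and $\Var J>0$. The average over them is denoted by $\E$. The
model of \cite{picco} is the case $q=3$, with $J_e=1$ or $1/10$.

Put $K_e=\beta J_e$ and $v_e=e^{K_e}-1$. The partition function is
\beq
\label{FK}
Z=\sum_\omega q^{k(\omega)}\prod_{e\in\omega}v_e,
\eeq
where $\omega$ is a set of open edges and $k(\omega)$ is its number of clusters. This
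defines the model for real $q\ge1$. The bond energy is
\beq
u_e=\langle\varepsilon_e\rangle=\frac{\partial\ln Z}{\partial K_e}
=1-(1-1/q)\,P(x\hbox{ and }y\hbox{ are not connected}).
\eeq
Probabilities of increasing events, and therefore $u_e$, increase when a coupling is
increased or when sites are wired together \cite{grimmett}. In particular
$\langle\varepsilon_e;\varepsilon_f\rangle=\partial u_e/\partial K_f\ge0$. The specific
heat is
\beq
\label{C}
C(L)=\frac{\beta^2}{L^2}\,\E\,\frac{\partial^2\ln Z}{\partial\beta^2}
=\frac1{L^2}\sum_{e,f}\E\big[K_eK_f\langle\varepsilon_e;\varepsilon_f\rangle\big].
\eeq

Let $\Lambda_r(e)$ be the set of the $(2r+1)^2$ edges whose midpoints are within
$\ell^1$ distance $r$ of the midpoint of $e$. Let $u_e^{1,r}$ and $u_e^{0,r}$ be the
values of $u_e$ when the edges outside $\Lambda_r(e)$ are all open, or all closed. Any
other boundary condition gives a value between these two. The boundary effect is
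\beq
m(r)=\E\big[u_e^{1,r}-u_e^{0,r}\big],
\eeq
which decreases with $r$. In the pure critical model it behaves like
$r^{-\Delta_\varepsilon}$ \cite{DM,pei}. Below, $c$ denotes absolute constants, which
may change from line to line.

\noindent{\bf Theorem.} {\it Let $1\le q\le4$, $\beta>0$ and
$\Theta=e^{\beta J_{\max}}/(\beta\sqrt{\Var J})$. For all $r\ge1$ and $L\ge2$,
\begin{align}
m(r)&\le c\,\Theta\,\frac{\ln^2(2r)}{r},\label{T1}\\
\sum_{f\in\Lambda_{2r}(e)\setminus\Lambda_r(e)}
\E\langle\varepsilon_e;\varepsilon_f\rangle&\le c\,\Theta^2\ln^2(2r),\label{T2}\\
C(L)&\le c\,e^{2\beta J_{\max}}\,\frac{J_{\max}^2}{\Var J}\,\ln^3L.\label{T3}
\end{align}
The bound (\ref{T2}) holds on any of the above lattices which contains
$\Lambda_{2r}(e)$, and hence on the infinite lattice. On the infinite lattice, the
energy per site $U$ satisfies
\beq
\label{T4}
|U(\beta)-U(\beta')|\le c'\,|\beta-\beta'|\,\ln^3\frac1{|\beta-\beta'|}
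\eeq
for $|\beta-\beta'|\le1/2$, with $c'$ uniform on compact subsets of $(0,\infty)$.}

The proof goes as follows. For $q\le4$, the interaction between the two boundaries of
an annulus is controlled by the loops which cross it (Lemma 1). The number of these
loops is bounded on average, under any boundary condition (Lemmas 2 and 3). The
interaction is therefore at most of order $\ln^2r$ (Lemma 4). On the other hand, the
disorder forces it to be at least of order $r\,m(r)$ (Lemma 5). Self-duality of the
disorder is not needed.

We use the loop representation \cite{BKW} of a connected graph drawn on the sphere.
Each edge is a diagonal of a {\it tile}, whose other diagonal is the dual edge. Each
side of a tile joins a site to a dual site. It is crossed by one {\it strand}, which we
orient so that the site is on its left. Two strands enter each tile and two leave it,
and the two states of the edge are the two ways of joining them. The strands then form
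$\ell(\omega)=k(\omega)+k^*(\omega)-1$ disjoint loops, where $k^*$ counts the dual
clusters. By Euler's formula, the weight in (\ref{FK}) is proportional to
\beq
n^{\ell(\omega)}\prod_{e\in\omega}x_e,\qquad n=\sqrt q\in[1,2],\qquad x_e=v_e/n.
\eeq
An edge is frozen closed or open by taking $x_e\to0$ or $\infty$.

We also allow a set $A$ of strands to be {\it cut}. A loop which is cut has weight $1$
instead of $n$. Let $\ell_A(\omega)$ be the number of loops which avoid $A$. Given
activities $y_s\ge0$, define the probability measure
\beq
\label{mu}
\mu(\omega,A)\propto n^{\ell_A(\omega)}\prod_{e\in\omega}x_e\prod_{s\in A}y_s.
\eeq
We write $i\to j$ for the event that $i,j\in A$ and that $j$ is the next cut strand
after $i$ along its loop.

\noindent{\bf Lemma 1.} {\it For $1\le n\le2$, any weights, and two strands $i\ne j$,}
\beq
\label{L1}
\big|{\rm Cov}_\mu(1_{i\in A},1_{j\in A})\big|\le\frac32\,
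\frac{\mu(i\to j)+\mu(j\to i)}{(1+y_i)(1+y_j)}.
\eeq

\noindent{\it Proof.} By continuity we may assume that all weights are positive and
finite. Keep $i$ and $j$ cut. The tiles and the other strands will be called
{\it switches}. Each switch has two states. We write $\tau$ for the state of all of
them, and $\tau^a$ for $\tau$ with the switch $a$ flipped. The weight of $\tau$ is
$w(\tau)=n^{\ell(\tau)}\prod_at_a(\tau)$. Here $\ell(\tau)$ counts the uncut loops, and
$t_a$ is $x_e$ for an open edge, $y_s$ for a cut strand and $1$ otherwise.

Split every strand $s$ at its middle into a half $s^-$ which arrives there and a half
$s^+$ which departs. These halves are the vertices of a graph $G(\tau)$. Its links are
the two junctions in each tile, and $s^-s^+$ for each uncut strand. On each cut strand
$s\ne i,j$ we put a {\it root} at $s^+$. The components of $G(\tau)$ are then
$\ell(\tau)$ cycles, some paths with one root each, and two paths $P_1,P_2$ without
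root, which start at $i^+$ and $j^+$.

For any graph with roots, let $W$ be the product over its components of the following
factors: $1$ for a tree with exactly one root, $n$ for a component with no root and
exactly one cycle, and $0$ otherwise. A {\it probe} is an additional root or link. In
the state $\tau$ we assign to it a vector of ${\mathbb R}^3$:
\begin{center}
\begin{tabular}{ll}
$(1,0,0)$ & root on $P_1$, or link from $P_1$ to a component other than $P_1,P_2$;\\
$(n,0,0)$ & link with both ends on $P_1$;\\
$(0,1,0)$, $(0,n,0)$ & the same two cases for $P_2$;\\
$(1,1,1)$ & link between $P_1$ and $P_2$;\\
$(0,0,0)$ & any other probe.
\end{tabular}
\end{center}
For $W$ to be nonzero, two probes $X,Y$ must supply exactly one root or cycle to each
of $P_1$ and $P_2$, or to their union if they are linked. Going through the table, we
find
\beq
\label{form}
W\big(G(\tau)+X+Y\big)=n^{\ell(\tau)}(X,Y),\qquad
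(X,Y)=X_1Y_2+X_2Y_1-(2-n)X_3Y_3.
\eeq
For instance, two links between $P_1$ and $P_2$ create one cycle, and $2-(2-n)=n$.

Let $\rho_i,\rho_j$ be the roots at $i^+,j^+$, and $h=\rho_i+\rho_j=(1,1,0)$. Since
$n\le2$, every vector $X$ satisfies
\beq
\label{sign}
(X,h)=0\quad\Longrightarrow\quad(X,X)=-2X_1^2-(2-n)X_3^2\le0.
\eeq
This is where $q\le4$ is essential. We claim that (\ref{sign}) survives the average
over $\tau$. More precisely, let $Y$ be a fixed linear combination of probes, and put
$Q(X,Y)=\sum_\tau w\,(X,Y)/\sum_\tau w$. Then
\beq
\label{hodge}
Q(Y,h)=0\quad\Longrightarrow\quad Q(Y,Y)\le0.
\eeq

To prove this, we attach a probe $X_a$ to each switch. For a tile, it is a link between
the two entering halves. For a strand $s$, it is a root at $s^+$ if $s$ is uncut, and
the link $s^-s^+$ if $s$ is cut. For a strand, $G(\tau)+X_a$ does not depend on the
state of $a$. For a tile, the four halves are joined by a tree in both states. In
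either case, $W(G(\tau)+X_a+X)$ does not depend on the state of $a$, for any further
probe $X$. By (\ref{form}), this has two consequences:
\begin{itemize}
\item[(i)] $w\,t_a^{-1}(X_a,Y)$ is unchanged when $a$ is flipped;
\item[(ii)] for $a\ne b$, $w\,t_a^{-1}t_b^{-1}(X_a,X_b)$ is nonnegative, and is
unchanged when $a$ or $b$ is flipped.
\end{itemize}
For a function $\varphi(\tau)$, put $\nabla_a\varphi=\varphi(\tau^a)-\varphi(\tau)$ and
$\Phi=\sum_at_a^{-1}(\nabla_a\varphi)X_a$. Since $\nabla_a\varphi$ is odd under the
flip of $a$, (i) gives $Q(\Phi,Y)=0$. Next we expand $Q(\Phi,\Phi)$. The terms $a=b$
are nonnegative by (\ref{form}). For $a\ne b$, we sum over the four states of $a,b$ and
use (ii), together with
\[
\sum_{\rm four\ states}\nabla_a\varphi\,\nabla_b\varphi
=\big(\varphi(\tau)-\varphi(\tau^a)-\varphi(\tau^b)+\varphi(\tau^{ab})\big)^2.
\]
This gives $Q(\Phi,\Phi)\ge0$.

The map $\varphi\mapsto(\Phi,h)$ is the generator of a Markov chain which flips $a$ at
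rate $t_a^{-1}(X_a,h)$. By (i), the chain is reversible with respect to $w$. The rate
is positive exactly when $P_1$ or $P_2$ arrives at $a$.

This chain is irreducible. Indeed, the directed graph of strands is connected, with two
entries and two exits per tile, and so it is strongly connected. Take a shortest
directed route from $\{i^+,j^+\}$ to a given switch $a$. It meets no switch twice and
does not pass through $i$ or $j$. Set the switches along the route, one after the
other, so that the path follows it. Then flip $a$, and restore the others in reverse
order. All these moves have positive rate, and their net effect is to flip $a$ alone.

If $Q(Y,h)=0$, the function $(Y,h)$ has mean zero. By irreducibility we can choose
$\varphi$ such that $(\Phi,h)=(Y,h)$ for every $\tau$. Then (\ref{sign}) gives
$0\ge Q(Y-\Phi,Y-\Phi)=Q(Y,Y)+Q(\Phi,\Phi)$, and (\ref{hodge}) follows.

We now apply (\ref{hodge}). Write the normalization of (\ref{mu}) as
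\[
Z_\mu=Z_{uu}+y_iZ_{cu}+y_jZ_{uc}+y_iy_jZ_{cc},
\]
according to whether $i$ and $j$ are uncut or cut. Let $\eta_i,\eta_j$ be the links
$i^-i^+$ and $j^-j^+$. Let $p,p'$ be the probabilities of $j\to i$ and $i\to j$, given
that both strands are cut. From (\ref{form}),
\begin{gather*}
Q(\rho_i,\rho_j)=1,\qquad Q(\rho_i,\rho_i)=0,\qquad Q(\eta_i,\rho_i)=p,\qquad
Q(\eta_i,\eta_i)=np,\\
Q(\eta_i,\rho_j)=Z_{uc}/Z_{cc}=:\lambda,\qquad Q(\eta_i,\eta_j)=Z_{uu}/Z_{cc}.
\end{gather*}
The same relations hold with $i,j$ exchanged and with $p',\lambda'$. One cut removes at
most one loop, so $1\le\lambda,\lambda'\le n$. The combination
\[
Y=(\eta_i-\lambda\rho_i)\pm(\eta_j-\lambda'\rho_j)-\tfrac12(p\pm p')\,h
\]
has $Q(Y,h)=0$. With $\kappa=Z_{uu}/Z_{cc}-\lambda\lambda'$, (\ref{hodge}) reads
\[
(n-2\lambda)p+(n-2\lambda')p'\pm2\kappa-\tfrac12(p\pm p')^2\le0.
\]
Since $2\lambda-n$, $2\lambda'-n$ and $p+p'$ are all at most $2$, we get
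$|\kappa|\le\frac32(p+p')$. Finally, the covariance in (\ref{L1}) equals
$y_iy_jZ_{cc}^2\,\kappa/Z_\mu^2$, while
\[
\mu(i\to j)+\mu(j\to i)=y_iy_j(p+p')Z_{cc}/Z_\mu,\qquad
Z_\mu\ge(1+y_i)(1+y_j)Z_{cc}.
\]
This proves (\ref{L1}).\qed

We turn to the number of crossing loops. We need a class of boundary conditions which
is large enough to include the effect of the cuts. Take a disc $B$ in a large box of
the square lattice. Take also sets $V$ of sites and $V^*$ of dual sites, outside $B$.
Freeze the edges which do not meet $B$ in any way, and give the others the weight
\beq
\label{class}
n^{k_V(\omega)+k^*_{V^*}(\omega)}\prod_{e\in\omega}x_e,
\eeq
where $k_V$ and $k^*_{V^*}$ count the clusters and dual clusters which avoid $V$ and
$V^*$. Let $\M(B)$ be the set of mixtures of these measures. Its definition is
symmetric under duality, and $\M(B)\subset\M(B')$ when $B'\subset B$.

Under (\ref{class}), the odds for $e$ to be open, given the other edges, are at most
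$nx_e=v_e$. They equal $x_e/n=v_e/q$ if one end of $e$ lies in a cluster which avoids
both $V$ and the other end. In what follows, an {\it arc} is a piece of a loop.

\noindent{\bf Lemma 2.} {\it Let $R$ be a rectangle of any orientation, centered on a
site, whose length exceeds its width by at least $20$. Let $B$ contain all points
within distance $10$ of $R$. Let $N_R$ be the largest number of disjoint arcs in $R$
joining its short sides. Then $\E\sup_{\nu\in\M(B)}\nu(N_R)\le c$.}

\noindent{\it Proof.} Call the short sides left and right. Move them inward by $2$ and
the long sides outward by $2$, to get a rectangle $R'$. A left or right {\it terminal}
is a site of $R'$ with an edge leaving through that side. Using only the edges inside
$R'$, let $N$ be the number of clusters which contain both a left and a right terminal.
Define $N^*$ in the same way on the dual lattice.

The $N_R$ arcs cut $R'$ into strips, which no open edge can leave. Each arc is
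accompanied, within distance $1$, by an open walk. This walk contains a crossing of
$R'$, which lies in one of the two strips next to the arc. Hence $N_R\le2N$, and
likewise $N_R\le2N^*$.

For a set $F$ of edges of $R'$, let $\pi(F)$ be the probability of an open crossing in
the model (\ref{FK}) on $F$, with all terminals wired together. It increases with $F$
and with the couplings. Define $\pi^*$ in the same way for the dual model, whose
weights are $q/v_e$. Let $R''$ be $R'$ turned by a right angle, so that the two
rectangles form a cross. Then
\beq
\label{odds}
\frac{\pi(R')}{1-\pi(R')}\cdot\frac{\pi^*(R'')}{1-\pi^*(R'')}\le q\le4.
\eeq

To see this, merge the left terminals of $R'$ into one site and the right terminals
into another. Join these two sites by an open edge passing through infinity. This plane
graph has one face above $R'$ and another below it. They are joined by a dual path
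exactly when $R'$ is not crossed. The dual graph is obtained from the dual edges of
$R''$ by adding edges and identifying sites, and the terminals at the two ends of $R''$
are identified with these two faces. These operations increase the crossing
probability. Wiring the two ends together multiplies the odds of a crossing by $q$,
which gives (\ref{odds}).

By (\ref{odds}), $\pi(R')$ and $\pi^*(R'')$ cannot both exceed $2/3$. The law of the
disorder is invariant under the rotation. So at least one of the events
$\pi(R')>2/3$ and $\pi^*(R')>2/3$ has probability at most $1/2$. We suppose that it is
the first and bound $N$. In the other case, the same argument bounds $N^*$.

Let $b$ be the largest number of disjoint sets $F$ with $\pi(F)>2/3$. The couplings in
each such set guarantee the increasing event $\pi(R')>2/3$. The inequality of van den
Berg and Kesten \cite{BK} states that an event of probability $p$ is guaranteed by $t$
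disjoint sets of independent variables with probability at most $p^t$. Therefore
\beq
\label{BK}
{\rm Prob}(b\ge t)\le2^{-t}.
\eeq

Now fix the couplings, and a measure $\nu$ of the form (\ref{class}). Reveal the
clusters of the left terminals one at a time, starting from the top, until $i\ge1$
crossing clusters are found. Then start from the bottom, until $j\ge1$ more are found.
All the edges of $R'$ which touch a revealed cluster are now known. Among the connected
components of the remaining edges, keep those which contain both a left and a right
terminal, and call their union $F_{ij}$. It lies between two revealed crossing
clusters, and it contains every crossing cluster not yet found.

The set $F_{ij}$ communicates with the outside only through its terminals, since its
other incident edges are closed. By the bounds on the odds given after (\ref{class})
and Holley's criterion \cite{grimmett}, its conditional law is dominated by the measure
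which defines $\pi(F_{ij})$. The same holds for the smaller sets obtained by continuing
the exploration from the top. Each further crossing cluster is thus found with
conditional probability at most $\pi(F_{ij})$, and
\beq
\label{tail}
\nu\big(N\ge i+j+l,\ \pi(F_{ij})\le2/3\big)\le(2/3)^l.
\eeq

Suppose that $N=N_0\ge(b+1)(l+1)+1$. For $t=0,\dots,b$, take $i=1+t(l+1)$ and
$j=N_0-i-l$. The corresponding $b+1$ sets $F_{ij}$ are separated from each other by
crossing clusters, so they are disjoint. By the definition of $b$, one of them has
$\pi\le2/3$. Hence (\ref{tail}) gives $\nu(N=N_0)\le(b+1)(2/3)^l$. We choose
$l=\lfloor(N_0-1)/(b+1)\rfloor-1$ and sum over $N_0$, which yields
$\nu(N)\le c\,(b+1)^3$. This bound does not depend on $\nu$, and its average is at most
$c$ by (\ref{BK}).\qed

Lemma 2 concerns only the long direction of a rectangle. We pass to annuli by a
geometric argument. We write $B(z,r)$ for the disc of center $z$ and radius $r$.

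\noindent{\bf Lemma 3.} {\it Let $M(z,r)$ be the largest number of disjoint arcs
crossing the annulus $B(z,2r)\setminus B(z,r)$. For all $z$ and all $r\ge1$,}
\[
\E\sup_{\nu\in\M(B(z,10r))}\nu\big(M(z,r)\big)\le c.
\]

\noindent{\it Proof.} Put $D=2\cdot10^4$ and $\delta=r/(2D)$. Let $\gamma_0$ be one of
the arcs, taken inside the annulus. We construct nested arcs $\gamma_t$, whose
end-to-end vectors $d_t$ satisfy $|d_t|\ge r-t\delta$.

If the width of $\gamma_t$ in the direction orthogonal to $d_t$ is at most
$|d_t|-\delta$, we stop and call $\gamma_0$ {\it straight}. Otherwise, let
$\gamma_{t+1}$ be the part of $\gamma_t$ between two extreme points in that direction.
The component of $d_{t+1}$ orthogonal to $d_t$ then exceeds $|d_t|-\delta$, which is at
least $r/2$ for $t<D$. So $|d_{t+1}-d_t|\ge r/2$, and one of the two pieces of
$\gamma_t\setminus\gamma_{t+1}$ has its ends at distance at least $r/4$. If we reach
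$t=D$, we have found $D$ disjoint pieces of this kind, and we call $\gamma_0$
{\it crooked}.

In the straight case, $\gamma_t$ crosses lengthwise a rectangle of length
$|d_t|-\delta/4$ and width $|d_t|-3\delta/4$, with a margin $\delta/8$ on all four
sides. It still does so if the corners are moved by a small fixed fraction of $r$.
Hence, for $r$ larger than an absolute constant $r_0$, there is a deterministic family
of at most $c$ rectangles such that every straight arc crosses one of them. These
rectangles lie in $B(z,8r)$, and can be chosen to satisfy the assumptions of Lemma 2
with $B=B(z,10r)$.

In the crooked case, each of the $D$ pieces crosses an annulus
$B(z',r/8)\setminus B(z',r/16)$, where $z'$ belongs to a square grid of mesh $r/16$ in
$B(z,3r)$. This grid has fewer than $D/2$ points. Counting both kinds of arcs,
\[
M(z,r)\le\sum_RN_R+\frac1D\sum_{z'}M(z',r/16).
\]
Let $f(r)$ be the supremum over $z$ of the average in the statement. Since
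$B(z',10r/16)\subset B(z,10r)$, Lemma 2 gives $f(r)\le c+\frac12f(r/16)$ for
$r\ge r_0$. For $1\le r\le r_0$, $M(z,r)$ is bounded by a constant. So $f$ is
bounded.\qed

We can now estimate the interaction across the annulus
$\Lambda_{2r}\setminus\Lambda_r$, where both sets are centered on the same edge. Freeze
all the edges of $\Lambda_r$ in the state $\xi$, and all the edges outside
$\Lambda_{2r}$ in the state $\xi'$, with $1$ for open and $0$ for closed. Let
$Z^{\xi\xi'}$ be the partition function of the annulus, and put
\beq
T(r)=\ln\frac{Z^{11}Z^{00}}{Z^{10}Z^{01}}.
\eeq
The cluster and loop normalizations give the same value for this ratio.

\noindent{\bf Lemma 4.} {\it For $r\ge50$, $\E\,T(r)\le c\ln^2r$.}

\noindent{\it Proof.} The tiles of $\Lambda_r$ and of $\Lambda_{2r}$ form two squares.
Let $\Gamma_1$ and $\Gamma_2$ be the sets of strands which cross their boundaries. Each
has at most $S=16r+4$ elements. Let $Z^{\xi\xi'}(A)$ be the loop partition function
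with the set $A$ cut, and put
\[
I^{\xi\xi'}=\ln\frac{Z^{\xi\xi'}(\Gamma_1\cup\Gamma_2)\,Z^{\xi\xi'}(\emptyset)}
{Z^{\xi\xi'}(\Gamma_1)\,Z^{\xi\xi'}(\Gamma_2)}.
\]
Cutting the whole of $\Gamma_1$ or of $\Gamma_2$ decouples its two sides. For such an
$A$, $Z^{\xi\xi'}(A)$ is a function of $\xi$ times a function of $\xi'$. It follows that
\beq
\label{TI}
T(r)=I^{11}+I^{00}-I^{10}-I^{01}.
\eeq

Fix $\xi,\xi'$. In (\ref{mu}), take the activity $y$ on $\Gamma_1$, $y'$ on $\Gamma_2$
and $0$ elsewhere. Then $I^{\xi\xi'}$ is the mixed difference of $\ln Z_\mu$ between
the values $0$ and $\infty$ of $y$ and $y'$. Therefore
\beq
\label{int}
I^{\xi\xi'}=\int_0^\infty\frac{dy}y\int_0^\infty\frac{dy'}{y'}
\sum_{i\in\Gamma_1,\,j\in\Gamma_2}{\rm Cov}_\mu(1_{i\in A},1_{j\in A}).
\eeq
By Lemma 1, the sum is at most $\frac32\mu({\cal N})/((1+y)(1+y'))$ in absolute value.
Here $\cal N$ is the number of pairs $i\in\Gamma_1$, $j\in\Gamma_2$ with $i\to j$, plus
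the number with $j\to i$.

Each of these pairs gives its own arc across the annulus. Cover the curve halfway
between the two boundaries with at most $c$ discs $B(z,\rho)$, where $\rho=r/50$. The
discs $B(z,10\rho)$ lie inside the annulus, and ${\cal N}\le\sum_zM(z,\rho)$.

To use Lemma 3, we compare the law of $\omega$ given $A$ with (\ref{class}). The
clusters and the dual clusters are the nodes of a tree, whose links are the loops. If
$\xi=0$, all the dual sites next to $\Gamma_1$ belong to a single node, which we call
the hub of $\Gamma_1$. In this case we put in $V$ the sites next to the cut strands of
$\Gamma_1$. If $\xi=1$, the hub is a primal cluster, and we put the dual sites next to
the cut strands in $V^*$. We do the same for $\Gamma_2$ and $\xi'$.

The loops which meet $A\cap\Gamma_1$ are then the links from the hub of $\Gamma_1$ to
the nodes that it marks, and similarly for $\Gamma_2$. In a tree, two distinct nodes
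have at most one common neighbor and are joined by at most one link. So the number of
loops meeting $A$, minus the number of nodes meeting $V\cup V^*$, is in $\{0,1\}$ if
$\xi=\xi'$ and in $\{-1,0\}$ otherwise. The law of $\omega$ given $A$ thus has density
at most $n\le2$ with respect to a measure which belongs to every $\M(B(z,10\rho))$.
Hence
\[
\mu({\cal N})\le\bar N:=2\sum_z\ \sup_{\nu\in\M(B(z,10\rho))}\nu\big(M(z,\rho)\big),
\]
and $\E\bar N\le c$ by Lemma 3.

We also have ${\cal N}\le2|A\cap\Gamma_1|$. Since $\mu(s\in A)\le y_s$, this gives
$\mu({\cal N})\le2Sy$, and likewise $\mu({\cal N})\le2Sy'$. Together,
\[
\mu({\cal N})\le(\bar N+2)\,\min(1,Sy)^{1/2}\min(1,Sy')^{1/2}.
\]
Each of the two integrals in (\ref{int}) now contributes at most $3+\ln S$. So
$|I^{\xi\xi'}|\le\frac32(\bar N+2)(3+\ln S)^2$, and the lemma follows from
(\ref{TI}).\qed

Up to this point, everything would also be true in the pure model. The variance of the
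disorder enters through the following estimate.

\noindent{\bf Lemma 5.} {\it Let $F$ be a finite set of edges and $g$ a function of the
couplings. Suppose that, as a function of each $K_f$ with $f\in F$,
\beq
\label{mob}
\frac{\partial g}{\partial K_f}=\frac{a_0\,e^{K_f}}{(a_1+a_2e^{K_f})(a_3+a_4e^{K_f})},
\qquad a_0,\dots,a_4\ge0.
\eeq
Suppose also that $g_0\le g\le g_0+T$, where $g_0$ and $T$ do not depend on the
couplings in $F$. Then}
\[
\sum_{f\in F}\E\,\frac{\partial g}{\partial K_f}\le\Theta\,|F|^{1/2}\,\E\,T.
\]

\noindent{\it Proof.} Unless it vanishes, (\ref{mob}) has a logarithmic derivative in
$[-1,1]$. So it varies by a factor at most $e^{\beta J_{\max}}$ over the range of
$K_f$. Fix the other couplings and let $K_f'$ be an independent copy of $K_f$. The
covariance of $g$ and $K_f$ is half the mean of $(g(K_f)-g(K_f'))(K_f-K_f')$, which is
at least $\Var K$ times the minimum of (\ref{mob}). Summing over $f$,
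\[
e^{-\beta J_{\max}}\,\Var K\,\sum_{f\in F}\E\,\frac{\partial g}{\partial K_f}
\le\E\Big[(g-g_0)\sum_{f\in F}(K_f-\E K_f)\Big]\le\E\,T\,\big(|F|\,\Var K\big)^{1/2}.
\]
In the last step we used independence and the Cauchy--Schwarz inequality.\qed

By deleting and contracting $f$, any partition function (\ref{FK}) with $q\ge1$ takes
the form $a_1+a_2e^{K_f}$ with $a_1,a_2\ge0$. Thus (\ref{mob}) holds for $g=u_e$ when
$f\ne e$. It also holds for the logarithm of a ratio of two partition functions,
provided that this ratio is increasing in $K_f$.

We first prove the bound (\ref{T1}) on the boundary effect. Let $g$ be the logarithm of
the ratio of the wired and free partition functions of $\Lambda_{2r}$, and take
$F=\Lambda_r$. For $f\in F$ we have $\Lambda_{2r}\subset\Lambda_{3r}(f)$, so that
\[
\frac{\partial g}{\partial K_f}\ge u_f^{1,3r}-u_f^{0,3r}\ge0.
\]
When all the couplings in $F$ go from $0$ to $\infty$, $g$ increases by exactly $T(r)$.
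Lemmas 4 and 5 then give, for $r\ge50$,
\beq
(2r+1)^2\,m(3r)\le c\,\Theta\,(2r+1)\ln^2r.
\eeq
Since $m$ is decreasing and $m\le1\le\Theta$, this proves (\ref{T1}) for all $r$.

We come to the specific heat. Apply Lemma 5 to $g=u_e$, with $g_0=u_e^{0,r}$ and
$T=u_e^{1,r}-u_e^{0,r}$. If the lattice contains $\Lambda_r(e)$, then for every set $F$
of edges outside $\Lambda_r(e)$,
\beq
\label{shell}
\sum_{f\in F}\E\langle\varepsilon_e;\varepsilon_f\rangle\le\Theta\,|F|^{1/2}\,m(r).
\eeq
The choice $F=\Lambda_{2r}(e)\setminus\Lambda_r(e)$ gives (\ref{T2}). For any $F$ not
containing $e$, (\ref{shell}) also holds with $m(r)$ replaced by $1$, since
$0\le u_e\le1$. The term $f=e$ is $u_e(1-u_e)\le1$.

Let $r_e$ be the largest power of $2$ such that $\Lambda_{r_e}(e)$ fits in the lattice.
We add (\ref{T2}) over the dyadic shells inside $\Lambda_{r_e}(e)$, and use
(\ref{shell}) for the edges outside. This gives
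\beq
\label{sum}
\sum_f\E\langle\varepsilon_e;\varepsilon_f\rangle\le c\,\Theta^2
\Big(\ln^3L+L\,\frac{\ln^2(2r_e)}{r_e}\Big).
\eeq
If no such set fits, (\ref{sum}) holds with $r_e=1$. With periodic or helical boundary
conditions, $r_e$ is of order $L$. In a box, $r_e$ is of the order of the distance from
$e$ to the boundary, and there are at most $cL$ edges at each distance. In both cases
the sum of (\ref{sum}) over $e$ is at most $c\,\Theta^2L^2\ln^3L$. Inserting this in
(\ref{C}), with $K_eK_f\le\beta^2J_{\max}^2$, we obtain (\ref{T3}).

Finally, let $U_L(\beta)$ be the averaged energy per site on the periodic lattice. It
satisfies $|U_L-U|\le2J_{\max}\,m(r_e)$ and $|dU_L/d\beta|=C(L)/\beta^2$. Taking $L$ of
order $1/|\beta-\beta'|$ gives (\ref{T4}). This completes the proof of the theorem.

We can now compare with the exponents quoted at the beginning. If the averaged energy
correlation decays like $R^{-2\Delta'_\varepsilon}$, the left side of (\ref{T2}) is of
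order $r^{2-2\Delta'_\varepsilon}$. If the energy has a singularity
$|\beta-\beta_c|^{1-\alpha}$, it must be compatible with (\ref{T4}). Hence
\beq
\Delta'_\varepsilon\ge1,\qquad\alpha\le0.
\eeq
The bounds of the theorem do not require these exponents to exist. The lower bound $1$
is close to both the numerical value $1.065\pm0.02$ and the perturbative value $1.02$,
and it excludes the pure value $4/5$.

The dependence of (\ref{T3}) on the disorder also agrees with the usual scaling
argument. For weak disorder, one expects the pure law $L^{2/5}$ to hold up to a
cross-over length of order $(\Var J)^{-5/2}$. At that length the specific heat has
reached the value $1/\Var J$.

In conclusion, we have proved that any bounded bond disorder removes the power law
divergence of the specific heat of the 3-state and 4-state Potts models. This
establishes the disappearance of the $L^{2/5}$ law observed in \cite{picco}, without
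replicas or scaling assumptions. We have not proved that $C(L)$ stays bounded. The cusp
itself, and the choice between $\Delta'_\varepsilon$ and $\Delta''_\varepsilon$, are
therefore not settled here. The power $3$ of the logarithm is surely not optimal, but
a constant bound is not expected in the whole range of $q$, since $C(L)\simeq\ln\ln L$
is predicted at $q=2$ \cite{DD}. The proof says nothing about the magnetic exponent,
and (\ref{sign}) fails for $q>4$.

\noindent{\large\bf Note}

Several ideas used above come from earlier work. The comparison of $T(r)$ with the
fluctuations of the disorder follows Aizenman and Wehr \cite{AW}, in the form given by
Aizenman and Peled \cite{AP} for the random field Ising model. Lemma 5 is a variant of
the estimate of \cite{CCFS}, and a similar treatment of discrete disorder appears in
\cite{SS}. The statement (\ref{hodge}) is an inequality of Hodge index type, like those
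satisfied by Lorentzian polynomials \cite{BH}. Proving such inequalities by the Bochner
method is an idea of Shenfeld and van Handel \cite{SvH}, and the sum over four states
is the discrete Bochner identity of \cite{BCDP}. Counting crossings by revealing them
one at a time is standard, see for instance \cite{CDH}. In related work, Wu and Yang
\cite{WY} compare free and wired boundary conditions on arbitrary graphs for $1<q<2$,
and Av\'erous and Mahfouf \cite{AM} treat $1<q\le4$ with a disorder which vanishes as
$L\to\infty$.

\begin{thebibliography}{99}
\small
\bibitem{harris} A.~B.~Harris, J. Phys. C {\bf 7} (1974) 1671.
\bibitem{pei} Y.~R.~Pei, {\it Mixing-rate and thermal exponents for planar
random-cluster models}, arXiv:2612.12312.
\bibitem{ludwig} A.~W.~W.~Ludwig, Nucl. Phys. B {\bf 285} (1987) 97.
\bibitem{DPP} Vl.~Dotsenko, M.~Picco and P.~Pujol, Nucl. Phys. B {\bf 455} (1995) 701.
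\bibitem{DDPP} Vik.~Dotsenko, Vl.~Dotsenko, M.~Picco and P.~Pujol, Europhys. Lett.
{\bf 32} (1995) 425.
\bibitem{picco} M.~Picco, {\it Numerical results for the 2D random bond 3-state Potts
model}, cond-mat/9507025.
\bibitem{jacobsen} J.~L.~Jacobsen, {\it Multiscaling of energy correlations in the
random-bond Potts model}, cond-mat/9912304.
\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher and T.~Spencer, Phys. Rev. Lett.
{\bf 57} (1986) 2999.
\bibitem{AW} M.~Aizenman and J.~Wehr, Commun. Math. Phys. {\bf 130} (1990) 489.
\bibitem{CS} L.~Chayes and K.~Shtengel, Commun. Math. Phys. {\bf 204} (1999) 353.
\bibitem{DHP} P.~Dario, M.~Harel and R.~Peled, {\it Quantitative disorder effects in
low-dimensional spin systems}, arXiv:2101.01711.
\bibitem{SS} Z.-Y.~Su and X.~Sun, {\it The rounding length of the planar random-bond
Potts model}, arXiv:2612.07742.
\bibitem{grimmett} G.~Grimmett, {\it The Random-Cluster Model}, Springer (2006),
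Chapters 2--4 and 6.
\bibitem{DM} H.~Duminil-Copin and I.~Manolescu, Forum Math. Pi {\bf 10} (2022) e23.
\bibitem{BKW} R.~J.~Baxter, S.~B.~Kelland and F.~Y.~Wu, J. Phys. A {\bf 9} (1976) 397.
\bibitem{BK} J.~van den Berg and H.~Kesten, J. Appl. Probab. {\bf 22} (1985) 556. For
general product spaces, see R.~Arratia, S.~Garibaldi and A.~W.~Hales, Bernoulli
{\bf 24} (2018) 433.
\bibitem{DD} Vik.~Dotsenko and Vl.~Dotsenko, Adv. Phys. {\bf 32} (1983) 129.
\bibitem{AP} M.~Aizenman and R.~Peled, Commun. Math. Phys. {\bf 372} (2019) 865.
\bibitem{BH} P.~Br\"and\'en and J.~Huh, Ann. of Math. {\bf 192} (2020) 821.
\bibitem{SvH} Y.~Shenfeld and R.~van Handel, Proc. Amer. Math. Soc. {\bf 147} (2019)
5385.
\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta, J. Funct. Anal.
{\bf 232} (2006) 222.
\bibitem{CDH} D.~Chelkak, H.~Duminil-Copin and C.~Hongler, {\it Crossing probabilities
in topological rectangles for the critical planar FK-Ising model}, arXiv:1312.7785.
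\bibitem{WY} W.~Wu and S.~Yang, {\it Continuity of the phase transition for the
random-cluster model with $1<q<2$}, arXiv:2612.37386.
\bibitem{AM} E.~Av\'erous and R.~Mahfouf, {\it The near-critical random bond
FK-percolation model}, arXiv:2509.08938.
\end{thebibliography}
\end{document}
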